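\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator\diag{diag}
\DeclareMathOperator\Hit{Hit}
\DeclareMathOperator\len{len}

\begin{document}

\title{Domination of Hilbert length spectra \\ of Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By comparing the Hilbert and the Blaschke metric, Tholozan showed that the length spectrum of a closed convex projective surface dominates that of a hyperbolic surface. He conjectured that in general every Hitchin representation into $PSL(n,\mathbb R)$ dominates a symplectic or orthogonal Hitchin representation. We prove this conjecture for all $n$, simultaneously for all fundamental weights and with a uniform multiplicative gain. The main step is a convexity theorem: any two Hitchin representations of a closed surface group are joined by a path along which all length functions are convex. The same method shows that every maximal representation into $Sp(2m,\mathbb R)$ dominates a Fuchsian one.
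\end{abstract}

Keywords: Hilbert distance, length spectrum, Hitchin representation, total positivity, maximal representation

MSC 2020: 22E40, 57K20, 53A20, 15B48

\section{Introduction}

A proper convex domain in real projective space carries the Hilbert distance $d^H$ and the Blaschke distance $d^B$. Tholozan \cite{Tholozan} proved that $d^B < d^H + 1$. Hildebrand \cite{Hildebrand} found the optimal form of this inequality for the class of centro-affine metrics, with the constant $\log 2$ in place of $1$. One of the two main applications of the inequality in \cite{Tholozan} is a comparison of the lengths of closed geodesics on convex projective surfaces. In this paper we extend that comparison to arbitrary rank.

Let $\lambda_1 \geq \dots \geq \lambda_n$ be the moduli of the eigenvalues of $g \in PGL(n,\mathbb R)$, normalized to have product $1$. For $1 \leq k \leq n-1$ put
\[ \ell_k(g) = \log(\lambda_1\cdots\lambda_k), \qquad L_k(g) = \frac{\ell_k(g) + \ell_k(g^{-1})}{2}.
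\]
If $g$ preserves a proper convex domain, then $L_1(g) = \frac12\log\frac{\lambda_1}{\lambda_n}$ is its translation length in the Hilbert metric.

Let $S$ be a closed oriented hyperbolic surface with fundamental group $\Gamma$. A representation $\Gamma \to PSL(n,\mathbb R)$ is \emph{Hitchin} if it can be continuously deformed to the composition of a Fuchsian representation with an irreducible representation of $PSL(2,\mathbb R)$. We denote by $\Hit_n$ the space of Hitchin representations modulo conjugation by $PGL(n,\mathbb R)$. Then $\Hit_2$ is Teichm\"uller space, and $\Hit_3$ is the space of convex projective structures on $S$ \cite{ChoiGoldman}. The dual representation $\rho^*(\gamma) = \rho(\gamma)^{-T}$ defines an involution of $\Hit_n$. We call its fixed points \emph{self-dual}. They are exactly the Hitchin representations into $PSp(2m,\mathbb R)$ if $n = 2m$, and into $PSO(m,m+1)$ if $n = 2m+1$. For $n = 3$ they are the hyperbolic structures.

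Tholozan deduced from his inequality that for every $\rho \in \Hit_3$ which is not hyperbolic there exist a hyperbolic $j \in \Hit_3$ and $K > 1$ such that $L_1(\rho(\gamma)) \geq K L_1(j(\gamma))$ for all $\gamma \in \Gamma$. Lee and Zhang \cite{LeeZhang} had suggested that Hitchin representations dominate Fuchsian ones in every dimension, but by an observation of Labourie this fails for $n \geq 4$ (see \cite{Tholozan}). Tholozan therefore conjectured that for every $\rho \in \Hit_n$ there is a \emph{self-dual} $j \in \Hit_n$ with $L_1(\rho(\gamma)) \geq L_1(j(\gamma))$ for all $\gamma$. If $\rho$ is self-dual, one may take $j = \rho$. We prove the conjecture in the following stronger form.

\begin{theorem} \label{thm:domination}
Let $\rho \in \Hit_n$ be not self-dual. Then there exist a self-dual $j \in \Hit_n$ and a constant $K > 1$ such that
\[ L_k(\rho(\gamma)) \geq K \cdot L_k(j(\gamma))
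\]
for all $\gamma \in \Gamma$ and all $k = 1,\dots,n-1$.
\end{theorem}

The Blaschke metric is available on $S$ only for $n = 3$, and our proof does not use it. The representations $\rho$ and $\rho^*$ have the same lengths $L_k$, and we shorten all of these lengths at once by passing to a midpoint between $\rho$ and $\rho^*$. Such midpoints are provided by the next result.

\begin{theorem} \label{thm:convexity}
Let $c$ be a simple closed geodesic on $S$, and let $\rho_0 \neq \rho_1$ be points of $\Hit_n$. Then there is a continuous path $\rho_t$, $t \in [0,1]$, joining them in $\Hit_n$ such that the function $t \mapsto \ell_k(\rho_t(\gamma))$ is convex for all $\gamma \in \Gamma$ and all $k$. It is strictly convex whenever the closed geodesic representing $\gamma$ crosses $c$.
\end{theorem}

As a consequence, Kerckhoff's theorem on the minima of length functions \cite{Kerckhoff} holds on Hitchin components.

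\begin{corollary} \label{cor:minimum}
Suppose that the closed geodesics representing $\gamma_1,\dots,\gamma_r \in \Gamma$ fill $S$, and let $a_1,\dots,a_r > 0$. Then for every $k$ the function $\sum_i a_i\ell_k(\rho(\gamma_i))$ has exactly one local minimum on $\Hit_n$, and this minimum is global. The same holds for $\sum_i a_iL_k(\rho(\gamma_i))$, and in this case the minimizer is self-dual.
\end{corollary}

Collier, Tholozan and Toulisse \cite{CTT} used maximal surfaces to show that maximal representations into $SO_0(2,q)$, and hence those into $Sp(4,\mathbb R)$, dominate Fuchsian representations. Our construction yields such an inequality for symplectic groups of every rank.

\begin{theorem} \label{thm:maximal}
Let $\rho: \Gamma \to Sp(2m,\mathbb R)$ be a maximal representation. Then there is a Fuchsian representation $j: \Gamma \to PSL(2,\mathbb R)$ such that $\ell_m(\rho(\gamma)) \geq m\,\ell_1(j(\gamma))$ for all $\gamma \in \Gamma$.
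\end{theorem}

For $n = 2$, convexity of lengths in shear coordinates is due to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS} and to Th\'eret \cite{Theret}. On punctured surfaces, convexity for all $n$ is an immediate consequence of the positivity of monodromy matrices in the coordinates of Fock and Goncharov \cite{FG}. That positivity has been used to dominate complex representations of punctured surface groups by positive ones \cite{GuptaSu,BarmanGupta}. Convexity along certain Hamiltonian flows has been studied in \cite{BridgemanLabourie}. The parameters which we use on closed surfaces are a redundant version of the coordinates of Bonahon and Dreyer \cite{BD1,BD2}. We construct them from scratch, because the proof depends on how the gluing along the closed leaf is parameterized. Inequalities related to Theorem \ref{thm:maximal} appear in the collar lemma of \cite{BurgerPozzetti}.

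\medskip

The paper is organized as follows. In Section \ref{sec:strategy} we describe the method and state the known facts on which we rely. Theorem \ref{thm:convexity} is proven in Section \ref{sec:convexity}, Theorem \ref{thm:domination} and Corollary \ref{cor:minimum} in Section \ref{sec:domination}, and Theorem \ref{thm:maximal} in Section \ref{sec:maximal}.

\section{Proof strategy: log-convex matrices} \label{sec:strategy}

We shall parameterize $\Hit_n$ by a convex cone in such a way that every $\rho(\gamma)$ is conjugate to a matrix whose minors are log-convex functions of the parameters. In this section we explain why this suffices.

Let $\Lambda^kP$ be the matrix of $k \times k$ minors of $P$, and let $r(\cdot)$ denote the spectral radius. Then $\ell_k(P) = \log r(\Lambda^kP)$ if $|\det P| = 1$. Inequalities between matrices are understood entry-wise, and $E_{ij}$ are the matrix units.

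Let ${\cal C}$ be a convex subset of a vector space. We call a matrix-valued function on ${\cal C}$ \emph{log-convex} if each of its minors $f$ is nonnegative and satisfies
\[ f((1-t)x_0 + tx_1) \leq f(x_0)^{1-t}f(x_1)^t, \qquad x_0,x_1 \in {\cal C},\quad t \in (0,1).
\]
Examples are the \emph{elementary factors}
\[ I + e^{\varphi(x)}E_{i,i+1}, \qquad I + e^{\varphi(x)}E_{i+1,i}, \qquad \diag(e^{\psi_1(x)},\dots,e^{\psi_n(x)}),
\]
where $\varphi,\psi_i$ are linear functions and $\sum_i\psi_i = 0$. By the Cauchy--Binet formula and H\"older's inequality, products of log-convex matrix functions are log-convex. The same holds for pointwise limits. The following lemma is essentially due to Kingman \cite{Kingman}.

\begin{lemma} \label{lem:kingman}
Let $t \in (0,1)$, $\theta > 0$, and let $A,A_0,A_1$ be nonnegative square matrices with $A_{ij} \leq \theta (A_0)_{ij}^{1-t}(A_1)_{ij}^t$ for all $i,j$. Then $r(A) \leq \theta\, r(A_0)^{1-t}r(A_1)^t$.
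\end{lemma}

\begin{proof}
By H\"older's inequality, relations of this form are preserved under matrix multiplication, with the constants $\theta$ being multiplied. Apply this to the $N$-th powers, sum all entries using H\"older's inequality again, take $N$-th roots, and let $N \to \infty$.
\end{proof}

Thus $\ell_k(P(x))$ is convex in $x$ if $P$ is log-convex with determinant $1$.

\medskip

Let $U_{>0}$ be the set of upper unipotent matrices all of whose minors are positive, except for those which vanish on all upper triangular matrices. For any reduced word $i_1,\dots,i_N$ of the longest permutation, $U_{>0}$ is the set of products $\prod_s(I + t_sE_{i_s,i_s+1})$ with $t_s > 0$ \cite{Lusztig}. It is a semigroup, normalized by the positive diagonal matrices. We call a matrix \emph{positive triangular} if it equals $uD$ with $u \in U_{>0}$ and $D$ positive diagonal.

From now on matrices are regarded as elements of $PGL(n,\mathbb R)$, and products of elementary factors are represented with determinant $1$. Let $F_+$ and $F_-$ be the complete flags fixed by the upper and the lower triangular matrices, respectively. Put
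\[ w = \sum_{i=1}^n (-1)^{i-1}E_{n+1-i,i}, \qquad P^\sharp = w^{-1}P^{-1}w.
\]
Then $w^2 = 1$ in $PGL(n,\mathbb R)$, and $w$ interchanges $F_+$ and $F_-$. The map $\sharp$ reverses products and sends $I + tE_{i,i+1}$ to $I + tE_{n+1-i,n-i}$. Hence it preserves the class of elementary factors, and it sends positive triangular matrices to transposes of positive triangular matrices.

\medskip

We identify the universal cover of $S$ with $\mathbb H^2$, and write $\gamma^-,\gamma^+ \in \partial\mathbb H^2$ for the repelling and the attracting fixed point of $\gamma \neq 1$. We use the following known facts.

\begin{itemize}
\item[(H1)] \cite{Labourie,FG} For a Hitchin representation $\rho$ there is a $\rho$-equivariant map $\xi$ from $\partial\mathbb H^2$ to the space of complete flags with the following property. If $a,b,z,z'$ are in positive cyclic order, then
\[ (\xi(a),\xi(b),\xi(z),\xi(z')) = g \cdot (F_+,F_-,uF_-,uu'F_-)
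\]
for some $g \in PGL(n,\mathbb R)$ and $u,u' \in U_{>0}$. For $\gamma \neq 1$ the eigenvalues of $\rho(\gamma)$ have distinct moduli, and $\xi(\gamma^-)$ is the repelling flag of $\rho(\gamma)$.
\item[(H2)] \cite{Hitchin} In Hitchin's parameterization of $\Hit_n$ by holomorphic differentials $q_2,\dots,q_n$, duality acts by $q_i \mapsto (-1)^iq_i$. Its fixed locus is the Hitchin component of $PSp(2m,\mathbb R)$ or of $PSO(m,m+1)$.
\item[(H3)] \cite{Parreau} A closed subset of $\Hit_n$ on which each of the functions $\rho \mapsto L_1(\rho(\gamma))$, $\gamma \in \Gamma$, is bounded is compact.
\end{itemize}

\section{Proof of Theorem \ref{thm:convexity}} \label{sec:convexity}

We first treat a single ideal triangle. The construction is a version of the one in \cite[Section 9]{FG}.

\begin{lemma} \label{lem:triangle}
There exist a finite-dimensional vector space $W$ and finite products $T_1,T_2,T_3$ of upper triangular elementary factors on $W$ such that the values of $(T_1,T_2,T_3)$ are exactly the triples of positive triangular matrices satisfying
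\begin{equation} \label{triangle}
T_1\,w\,T_3\,w\,T_2\,w = 1.
\end{equation}
\end{lemma}

\begin{proof}
For each triple of nonnegative integers with $p+q+r = n-2$ choose positive numbers $\alpha_{pqr},\beta_{pqr},\kappa_{pqr}$. Consider vectors $v_{pqr} \in \mathbb R^n$, $p+q+r = n-1$, which satisfy
\begin{equation} \label{three_term}
\alpha_{pqr}v_{p+1,q,r} + \beta_{pqr}v_{p,q+1,r} + \kappa_{pqr}v_{p,q,r+1} = 0.
\end{equation}
We may prescribe an arbitrary basis for the vectors with $r = 0$, and this determines all others. Let $g_1,g_2,g_3$ be the matrices with $i$-th columns $v_{n-i,i-1,0}$, $v_{0,n-i,i-1}$, $v_{i-1,0,n-i}$, respectively.

Put $\tilde v_{pqr} = (-1)^rv_{pqr}$. Then the $i$-th column of $g_3w$ is $\tilde v_{n-i,0,i-1}$, and
\[ \tilde v_{p,q,r+1} = \frac{\beta_{pqr}}{\kappa_{pqr}}\left( \tilde v_{p,q+1,r} + \frac{\alpha_{pqr}}{\beta_{pqr}}\tilde v_{p+1,q,r} \right).
\]
Start with $g_1$. For $r = 0,\dots,n-2$, and for $i = n,n-1,\dots,r+2$ in this order, replace the $i$-th column $\tilde v_{n-i,i-1-r,r}$ by $\tilde v_{n-i,i-2-r,r+1}$. Each step is a right multiplication by $I + \frac{\alpha}{\beta}E_{i-1,i}$ and by a diagonal matrix with one entry $\frac{\beta}{\kappa}$ and all other entries $1$. We end with $g_3w$. Hence $g_3w = g_1A_1$, where $A_1$ is a product of elementary factors in the variables $\log\alpha,\log\beta,\log\kappa$. The indices $i-1$ form a reduced word of the longest permutation, so $A_1$ is positive triangular. For $\beta = \kappa = 1$ it takes every value in $U_{>0}$.

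The form of \eqref{three_term} is invariant under cyclic permutations of $p,q,r$. Thus
\begin{equation} \label{model}
g_{s-1}w = g_sA_s, \qquad s \in \mathbb Z/3\mathbb Z,
\end{equation}
with all three $A_s$ of the same kind. Replace $g_s$ by $g_sD_s$, where the $D_s$ are positive diagonal matrices whose logarithms are additional variables. Then $A_s$ is replaced by $T_s = D_s^{-1}A_sw^{-1}D_{s-1}w$, and \eqref{model} implies \eqref{triangle}.

Conversely, let a positive triangular triple satisfy \eqref{triangle}. Define $g_s'$ by $g_1' = I$ and $g'_{s-1}w = g'_sT_s$. Take $g_1 = I$ and choose the parameters such that $A_1$ equals $T_1$ up to a positive diagonal factor on the right. Then $g_3' = g_3D_3$ with $D_3$ positive diagonal. The matrix
\[ g_2^{-1}g_2' = w^{-1}A_3^{-1}D_3T_3w = A_2T_2^{-1}
\]
is both lower triangular and upper triangular with positive diagonal. Hence $g_2' = g_2D_2$ with $D_2$ positive diagonal, and the given triple is attained.
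\end{proof}

Let $\rho$ be a Hitchin representation with flag map $\xi$. Write $(a,b)$ for the oriented geodesic from $a$ to $b$. We say that $z \in \partial\mathbb H^2$ lies \emph{ahead} of $(a,b)$ if $a,b,z$ are in positive cyclic order. A \emph{frame} on $(a,b)$ is an element $g \in PGL(n,\mathbb R)$ such that $gF_+ = \xi(a)$, $gF_- = \xi(b)$, and $\xi(z) \in gU_{>0}F_-$ for some $z$ ahead of $(a,b)$. For given $z$, such a $g$ exists and is unique up to a positive diagonal factor on the right. By (H1) the notion does not depend on $z$.

\begin{lemma} \label{lem:frames}
Let $g$ be a frame on $(a,b)$. If $z$ lies ahead of $(a,b)$, then the frames on $(a,z)$ have the form $gT$ with $T$ positive triangular. Moreover, $gw$ is a frame on $(b,a)$.
\end{lemma}

\begin{proof}
Let $\xi(z) = guF_-$ with $u \in U_{>0}$. Applying (H1) to $a,b,z,z'$, where $z'$ lies ahead of $(a,z)$, we see that $gu$ is a frame on $(a,z)$. This proves the first claim.

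Now consider \eqref{model} with $g_1 = g$ and $A_1 = u$. It gives $g_2F_+ = \xi(b)$, $g_2F_- = \xi(z)$, and $g_2A_2F_- = \xi(a)$. Hence $g_2$ is a frame on $(b,z)$. By the first claim $g_2A_2 = gw$ is a frame on $(b,a)$.
\end{proof}

We now construct the parameter space. Fix a lift $\tilde c \subset \mathbb H^2$ of $c$ and a generator $\delta$ of its stabilizer, and put $a = \delta^-$. Spinning an ideal triangulation of $S \setminus c$ around $c$, we obtain a geodesic lamination which consists of $c$ and finitely many isolated leaves, and whose complement is a finite union of ideal triangles. We choose the directions of spinning such that on both sides of $\tilde c$ the leaves accumulating on $\tilde c$ have the endpoint $a$. Then every vertex of a lifted triangle lies in the orbit $\Gamma a$.

In the sequel, a \emph{leaf} is an oriented lift of an isolated leaf, and $\bar e$ is the leaf $e$ with reversed orientation. The leaves starting at $a$ form two \emph{fans} $e_m = (a,z_m)$ and $e_m' = (a,z_m')$, $m \in \mathbb Z$, one on each side of $\tilde c$. We number them such that both converge to $\tilde c$ as $m \to +\infty$, and such that
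\[ a,\ z_m,\ z_{m+1},\ \delta^+,\ z'_{m+1},\ z'_m
\]
are in positive cyclic order. There are $p,p' > 0$ with $\delta e_m = e_{m+p}$ and $\delta e'_m = e'_{m+p'}$.

A \emph{cocycle} is a map $M$ from pairs of leaves to $PGL(n,\mathbb R)$ such that
\[ M(e,e')M(e',e'') = M(e,e''), \quad M(\gamma e,\gamma e') = M(e,e'), \quad M(e,\bar e) = w.
\]
It defines a representation $\gamma \mapsto M(e_0,\gamma e_0)$, and it satisfies $M(\bar e',\bar e) = M(e,e')^\sharp$.

Let a point $x$ consist of one element of $W$ for each triangle on $S$ and of the logarithm of a positive diagonal matrix $E$ of determinant $1$. Label the vertices of each triangle by $v_1,v_2,v_3$ in positive order, equivariantly, and assign to its corners the \emph{corner matrices}
\[ M_x((v_s,v_{s+1}),(v_s,v_{s-1})) = T_s
\]
from Lemma \ref{lem:triangle}. In each component of the complement of the lifts of $c$ the triangles are glued along a tree. Together with \eqref{triangle}, this shows that the corner matrices and the rule $M_x(e,\bar e) = w$ define $M_x$ consistently on pairs of leaves in the same component. In particular, we obtain the products of corner matrices
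\[ N = M_x(e_0,e_p), \qquad N' = M_x(e'_{p'},e'_0).
\]
Let $H,H'$ be their diagonal parts. Their logarithms are linear in $x$, and hence
\[ {\cal C} = \{ x \mid H' = H^{-1},\ H_{11} < \dots < H_{nn} \}
\]
is a convex cone. For $x \in {\cal C}$ define the \emph{crossing matrix}
\begin{equation} \label{crossing}
C = \lim_{m \to \infty} N^mEN'^m.
\end{equation}
To see that the limit exists, write $N = uH$ and $N' = H^{-1}u'$ with $u,u'$ upper unipotent. Then
\[ N^mEN'^m = u\,(HuH^{-1})\cdots(H^{m-1}uH^{1-m}) \cdot E \cdot (H^{m-1}u'H^{1-m})\cdots(Hu'H^{-1})\,u'.
\]
The matrices $H^iuH^{-i}$ and $H^iu'H^{-i}$ tend to $I$ exponentially fast, locally uniformly in $x$. Thus $C$ is a continuous log-convex function on ${\cal C}$, and $C = NCN'$.

Set $M_x(\gamma e_0,\gamma e'_0) = C$ for all $\gamma \in \Gamma$. The relation $C = NCN'$ says that the pairs $(\delta^me_0,\delta^me_0')$, $m \in \mathbb Z$, all define the same extension of $M_x$ across $\tilde c$. Since the components are glued along a tree, we obtain a cocycle $M_x$. Let $\rho_x$ be the corresponding representation.

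\begin{lemma} \label{lem:onto}
The map $x \mapsto \rho_x$ is a continuous surjection from ${\cal C}$ onto $\Hit_n$.
\end{lemma}

\begin{proof}
Let $\rho$ be a Hitchin representation. The group $\Gamma$ acts freely on the unoriented isolated leaves. By Lemma \ref{lem:frames} we may hence choose frames $g(e)$ on all leaves such that $g(\gamma e) = \rho(\gamma)g(e)$ and $g(\bar e) = g(e)w$. Then $M(e,e') = g(e)^{-1}g(e')$ is a cocycle whose representation is conjugate to $\rho$. Its corner matrices are positive triangular and satisfy \eqref{triangle}, so they are given by points of $W$.

The matrices $N$ and $N'$ represent $\rho(\delta)$ and $\rho(\delta)^{-1}$ in bases adapted to the repelling flag $\xi(a)$ of $\rho(\delta)$. Hence $H' = H^{-1}$, and the entries of $H$ increase. The matrix $\tilde C = M(e_0,e_0')$ is positive triangular by Lemma \ref{lem:frames}. Let $E$ be its diagonal part. This defines a point $x \in {\cal C}$. By invariance we have
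\[ \tilde C = N^m\tilde CN'^m = (N^mH^{-m})(H^m\tilde CH^{-m})(H^mN'^m).
\]
The outer factors converge as above, and the middle factor tends to $E$. Thus $\tilde C$ equals \eqref{crossing}, and $M = M_x$.

Finally, $\rho_x$ depends continuously on $x$, the set ${\cal C}$ is connected, and some $\rho_x$ is Hitchin. Therefore every $\rho_x$ is Hitchin.
\end{proof}

Write $e \prec e'$ if a geodesic crosses first $e$ and then $e'$, each time towards the side ahead of the leaf.

\begin{lemma} \label{lem:factorization}
If $e \prec e'$, then $M_x(e,e')$ is a finite product of matrices $T$, $T^\sharp$, $C$, $C^\sharp$, where $T$ runs through the corner matrices and the sequence of factors does not depend on $x$. In particular, it is log-convex. If $e,e'$ have no common endpoint, then all its minors are positive.
\end{lemma}

\begin{proof}
Follow the geodesic from $e$ to $e'$, and orient every leaf it meets such that it is crossed towards the side ahead. The segment meets finitely many lifts of $c$. Near each of them it crosses translates of both $\delta^me_0$ and $\delta^me'_0$ for large $m$. The passage between these two leaves contributes $C$ or $C^\sharp$, depending on the direction. Outside of these passages finitely many leaves are crossed, and consecutive ones are sides of a triangle. They contribute a corner matrix $T$ if they have the same initial point, and a matrix $T^\sharp$ if they have the same terminal point.

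The factors $T,C$ keep the initial point of the leaf, and the factors $T^\sharp,C^\sharp$ keep the terminal point. If $e,e'$ have no common endpoint, then both kinds occur. Since $C = NCN'$, we may assume that a factor $T$ and a factor $T^\sharp$ occur. The product of a positive triangular matrix and the transpose of another one, in either order, has only positive minors by the Cauchy--Binet formula. Inserting the remaining factors preserves this, because they have nonnegative minors and positive principal minors.
\end{proof}

The next lemma shows that the single matrix $C$ detects every non-trivial change of the representation.

\begin{lemma} \label{lem:strict}
Let $x_0,x_1 \in {\cal C}$ be such that $\rho_{x_0},\rho_{x_1}$ are not conjugate, and let $1 \leq k \leq n-1$. Then each of $C$ and $C^\sharp$ has a $k \times k$ minor which is positive and strictly log-convex on the segment $[x_0,x_1]$.
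\end{lemma}

\begin{proof}
Expand \eqref{crossing} into elementary factors and move all diagonal factors to the right. We get
\[ C = \Big( \prod_s f_s \Big) E, \qquad f_s = I + e^{\varphi_s(x)}E_{i_s,i_s+1},
\]
with linear functions $\varphi_s$. Here $s$ runs first through the elementary factors of the corners between $e_0,e_1,e_2,\dots$, and then through those of the corners between $\dots,e_2',e_1',e_0'$. The $\varphi_s$ do not depend on the exponent $m$ in \eqref{crossing}, because $H' = H^{-1}$.

Let $J$ be a set of $k$ indices containing $i$ but not $i+1$, and let $J'$ be obtained from $J$ by replacing $i$ with $i+1$. The minor of $C$ with rows $J$ and columns $J'$ is the product of the exponential of a linear function and the sum
\[ \sigma_i = \sum_{s:\, i_s = i} e^{\varphi_s}.
\]
Likewise, $C^\sharp$ has a $k \times k$ minor of this form. The sum $\sigma_i$ is strictly log-convex on $[x_0,x_1]$ unless $\varphi_s(x_1) - \varphi_s(x_0)$ has the same value for all $s$ with $i_s = i$. Suppose that this exceptional case occurs for every $i$. We shall show that $\rho_{x_0},\rho_{x_1}$ are then conjugate.

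By assumption there is a positive diagonal matrix $\Delta$ with $f_s(x_1) = \Delta f_s(x_0)\Delta^{-1}$ for all $s$. Let $e$ be one of the leaves $e_m,e'_m$ with $m \geq 0$. Then $M_x(e_0,e)$ is the product of the $f_s$ preceding $e$ and a diagonal matrix. Hence
\begin{equation} \label{gauge}
M_{x_1}(e_0,e) = \Delta\, M_{x_0}(e_0,e)\, D_e
\end{equation}
with $D_e$ diagonal.

For a vertex $v$ put $\xi_x(v) = M_x(e_0,e)F_+$, where $e$ is any leaf starting at $v$. This is well-defined, because $M_x$ is upper triangular on pairs of leaves with the same initial point. The map $\xi_x$ is $\rho_x$-equivariant, and it sends the terminal point of $e$ to $M_x(e_0,e)F_-$. For a triangle $\tau$ let $h_\tau \in PGL(n,\mathbb R)$ be an element with $\xi_{x_1} = h_\tau\xi_{x_0}$ on the vertices of $\tau$. There is at most one such element, since the triple $(F_+,F_-,uF_-)$ with $u \in U_{>0}$ has trivial stabilizer. If it exists, then
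\begin{equation} \label{equivariance}
h_{\gamma\tau} = \rho_{x_1}(\gamma)\,h_\tau\,\rho_{x_0}(\gamma)^{-1}.
\end{equation}

By \eqref{gauge} we have $h_\tau = \Delta$ for all triangles of the two fans with index $m \geq 0$. Applying \eqref{equivariance} to negative powers of $\delta$, we find that $h_\tau$ exists and is the same for all triangles with vertex $a$. All vertices lie in $\Gamma a$, so $h_\tau$ exists for every $\tau$ and agrees on triangles with a common vertex. Any two triangles are joined by a chain in which consecutive triangles have a common vertex. Thus $h_\tau$ does not depend on $\tau$, and by \eqref{equivariance} it conjugates $\rho_{x_0}$ to $\rho_{x_1}$.
\end{proof}

Fix $R > 0$. Call a geodesic segment \emph{$c$-good} if it has length at most $R$ and its interior crosses at least three lifts of $c$. Let $\nu_c(\gamma)$ be the largest number of $c$-good segments with disjoint interiors which fit into one period of the axis of $\gamma$.

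\begin{lemma} \label{lem:gain}
For all $\gamma,k$ the function $\ell_k(\rho_x(\gamma))$ is convex on ${\cal C}$. Let $x_0,x_1$ be as in Lemma \ref{lem:strict}, and let $y$ be the midpoint of two distinct points $y_0,y_1 \in [x_0,x_1]$. Then there is an $\varepsilon > 0$ such that for all $\gamma,k$
\begin{equation} \label{gain}
\ell_k(\rho_y(\gamma)) \leq \frac{\ell_k(\rho_{y_0}(\gamma)) + \ell_k(\rho_{y_1}(\gamma))}{2} - \varepsilon\,\nu_c(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
If $\gamma$ is conjugate to a power of $\delta$, then $\ell_k(\rho_x(\gamma))$ is linear in $\log H$, and $\nu_c(\gamma) = 0$. Otherwise the axis of $\gamma$ crosses a leaf $e$, which we orient such that $e \prec \gamma e$. Then $\rho_x(\gamma)$ is conjugate to $M_x(e,\gamma e)$, and convexity follows from Lemmas \ref{lem:factorization} and \ref{lem:kingman}.

Up to the action of $\Gamma$ there are finitely many triples of lifts $\tilde c_1,\tilde c_2,\tilde c_3$ which are crossed in this order by a segment of length at most $R$. For each of them choose leaves $e \prec f \prec f' \prec e'$ as follows. The leaves $f,f'$ lie on the two sides of $\tilde c_2$, are very close to it, and $M_x(f,f')$ equals $C$ or $C^\sharp$. The leaves $e,e'$ lie between $\tilde c_1$ and $\tilde c_3$ and are very close to $\tilde c_1,\tilde c_3$, respectively. Distinct lifts of $c$ have no common endpoints. We may thus arrange that the four leaves separate $\tilde c_1$ from $\tilde c_3$, and that neither $e,f$ nor $f',e'$ have a common endpoint.

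Consider the \emph{block}
\[ B(x) = M_x(e,e') = M_x(e,f)\,M_x(f,f')\,M_x(f',e').
\]
By Lemma \ref{lem:factorization} all minors of the outer factors are positive. Hence every entry of $\Lambda^kB$ is a sum of log-convex terms, one of which is positive and strictly log-convex on $[x_0,x_1]$ by Lemma \ref{lem:strict}. There are finitely many blocks and entries. So for some $\varepsilon > 0$ each of these entries $b$ satisfies
\[ b(y) \leq e^{-\varepsilon}\sqrt{b(y_0)b(y_1)}.
\]

The axis of $\gamma$ crosses the leaves of one block inside each $c$-good segment. Thus $\rho_x(\gamma)$ is conjugate to a product of $\nu_c(\gamma)$ blocks and of further log-convex matrices. Lemma \ref{lem:kingman} with $t = \frac12$ and $\theta = e^{-\varepsilon\nu_c(\gamma)}$ yields \eqref{gain}.
\end{proof}

We can now prove Theorem \ref{thm:convexity}. By Lemma \ref{lem:onto} there are $x_0,x_1 \in {\cal C}$ representing $\rho_0,\rho_1$. Let $\rho_t$ be the representation defined by $(1-t)x_0 + tx_1$. Convexity holds by Lemma \ref{lem:gain}. If $\gamma$ crosses $c$, then $\nu_c(\gamma^3) \geq 1$ for $R$ large enough. Since $\ell_k(g^3) = 3\ell_k(g)$, inequality \eqref{gain} shows that $\ell_k(\rho_t(\gamma))$ is not affine on any subinterval. Hence it is strictly convex.

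\section{Proof of Theorem \ref{thm:domination} and Corollary \ref{cor:minimum}} \label{sec:domination}

We have $\ell_k(\rho^*(\gamma)) = \ell_k(\rho(\gamma^{-1}))$, and hence $L_k(\rho^*(\gamma)) = L_k(\rho(\gamma))$. Let us first prove the inequality with $K = 1$.

\begin{lemma} \label{lem:weak}
For every $\rho \in \Hit_n$ there is a self-dual $j \in \Hit_n$ such that $L_k(j(\gamma)) \leq L_k(\rho(\gamma))$ for all $\gamma,k$.
\end{lemma}

\begin{proof}
Consider the set
\[ X = \{ \eta \in \Hit_n \mid L_k(\eta(\gamma)) \leq L_k(\rho(\gamma))\ \mbox{for all}\ \gamma,k \}.
\]
It contains $\rho$, it is invariant under duality, and it is compact by (H3). Fix a simple closed geodesic $c$ and an element $\gamma_0$ which crosses it. Let $j$ minimize $L_1(\eta(\gamma_0))$ over $\eta \in X$.

Suppose that $j \neq j^*$, and let $\eta$ be the midpoint of the path from $j$ to $j^*$ given by Theorem \ref{thm:convexity}. Applying that theorem to $\gamma$ and $\gamma^{-1}$, we get $L_k(\eta(\gamma)) \leq L_k(j(\gamma))$ for all $\gamma,k$, with strict inequality for $\gamma = \gamma_0$. Thus $\eta \in X$, which contradicts the minimality of $j$.
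\end{proof}

Let now $\rho \neq \rho^*$. Choose simple closed geodesics $c_1,c_2$ which fill $S$. They cut $S$ into finitely many convex polygons. Hence there is an $R$ such that the interior of every geodesic segment of length $R$ crosses $c_1 \cup c_2$ at least five times. Every such segment is $c_1$-good or $c_2$-good. With $\len(\gamma)$ denoting the hyperbolic length, we obtain
\begin{equation} \label{filling}
\nu_{c_1}(\gamma) + \nu_{c_2}(\gamma) \geq \lfloor \len(\gamma)/R \rfloor.
\end{equation}

Let $\eta_1$ be the midpoint of the path from $\rho$ to $\rho^*$ constructed with the curve $c_1$. Since $\nu_c(\gamma^{-1}) = \nu_c(\gamma)$, inequality \eqref{gain} gives
\[ L_k(\eta_1(\gamma)) \leq L_k(\rho(\gamma)) - \varepsilon_1\nu_{c_1}(\gamma).
\]
In particular, $\eta_1 \neq \rho$. Let $\eta_2$ be the midpoint of the path from $\rho$ to $\eta_1$ constructed with the curve $c_2$. Again by \eqref{gain},
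\[ L_k(\eta_2(\gamma)) \leq L_k(\rho(\gamma)) - \frac{\varepsilon_1}{2}\nu_{c_1}(\gamma) - \varepsilon_2\nu_{c_2}(\gamma).
\]
Here $\varepsilon_1,\varepsilon_2 > 0$ do not depend on $\gamma,k$. Apply this inequality and \eqref{filling} to $\gamma^r$, divide by $r$, and let $r \to \infty$. We get
\[ L_k(\eta_2(\gamma)) \leq L_k(\rho(\gamma)) - \varepsilon\len(\gamma), \qquad \varepsilon = R^{-1}\min\left(\frac{\varepsilon_1}{2},\varepsilon_2\right).
\]

On the other hand, $L_k(\rho(\gamma)) \leq A\len(\gamma)$ for some constant $A > \varepsilon$. Indeed, matrix norms are submultiplicative, and the word metric of $\Gamma$ is quasi-isometric to the hyperbolic metric. Thus
\[ L_k(\eta_2(\gamma)) \leq \left(1 - \frac{\varepsilon}{A}\right)L_k(\rho(\gamma)).
\]
Lemma \ref{lem:weak}, applied to $\eta_2$, now proves Theorem \ref{thm:domination} with $K = (1 - \varepsilon/A)^{-1}$. By (H2) the representation $j$ is a symplectic or orthogonal Hitchin representation, as required in Tholozan's conjecture.

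\medskip

We turn to Corollary \ref{cor:minimum}. The function $k \mapsto \ell_k(g)$ is concave and vanishes at $k = 0$ and $k = n$. Hence $\ell_l(g) \leq n\,\ell_k(g)$ for all $1 \leq k,l \leq n-1$. On a sublevel set of either function in the corollary, the lengths $L_k(\rho(\gamma_i))$ are therefore bounded.

By \cite{MartoneZhang}, for each $\rho \in \Hit_n$ there is a geodesic current whose intersection number with every $\gamma$ equals $L_k(\rho(\gamma))$. The currents whose intersection numbers with a filling family are bounded by a given constant form a compact set \cite{Bonahon}. Thus $L_k(\rho(\gamma))$, and with it $L_1(\rho(\gamma))$, is bounded on the sublevel set for every fixed $\gamma$. By (H3) a global minimum exists.

Any simple closed geodesic $c$ is crossed by one of the $\gamma_i$. By Theorem \ref{thm:convexity}, every other point of $\Hit_n$ is joined to the minimizer by a path along which the function is strictly convex. Such a point cannot be a local minimum. The second function is invariant under duality, so its unique minimizer is self-dual. This proves Corollary \ref{cor:minimum}.

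\section{Proof of Theorem \ref{thm:maximal}} \label{sec:maximal}

We write elements of $Sp(2m,\mathbb R)$, up to sign, as $2 \times 2$ block matrices. For symmetric $Z$ and invertible $A$ put
\[ {\bf u}(Z) = \begin{pmatrix} I & Z \\ 0 & I \end{pmatrix}, \qquad {\bf d}(A) = \begin{pmatrix} A & 0 \\ 0 & A^{-T} \end{pmatrix}, \qquad {\bf w} = \begin{pmatrix} 0 & -I \\ I & 0 \end{pmatrix}.
\]
Then ${\bf w}^{-1}P^{-1}{\bf w} = P^T$ for symplectic $P$. In particular, for $n = 2$ the map $\sharp$ is transposition. Let $V_+ = \mathbb R^m \oplus 0$ and $V_- = 0 \oplus \mathbb R^m$.

We use the following property of a maximal representation $\rho$ \cite{BILW}. For a suitable orientation of $S$ there is a $\rho$-equivariant map $\xi$ from $\partial\mathbb H^2$ to the space of Lagrangian subspaces which sends every positively ordered triple to an $Sp(2m,\mathbb R)$-translate of $(V_+,V_-,{\bf u}(I)V_-)$. Moreover, for $\gamma \neq 1$ all eigenvalues of $\rho(\gamma)$ on $\xi(\gamma^-)$ have modulus less than $1$.

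For a block matrix $P = (P_{ij})$ let $|P|$ be the $2 \times 2$ matrix with entries $|\det P_{ij}|^{1/m}$. Let ${\cal G}$ be the set of matrices ${\bf u}(Z){\bf d}(A)$ with $Z$ positive semi-definite, together with their transposes.

\begin{lemma} \label{lem:minkowski}
If $P_1,\dots,P_r \in {\cal G}$, then $|P_1\cdots P_r| \geq |P_1|\cdots|P_r|$.
\end{lemma}

\begin{proof}
Consider block columns with upper block $X$ and lower block $Y$ such that $X^TY$ is symmetric and positive semi-definite. Both block columns of the identity have this property, and it is preserved under left multiplication by ${\cal G}$. The matrix ${\bf d}(A)$ multiplies $|\det X|^{1/m}$ and $|\det Y|^{1/m}$ by the diagonal entries of $|{\bf d}(A)|$. By induction and the symmetry between $X$ and $Y$, it hence suffices to show that
\[ |\det(X + ZY)|^{1/m} \geq |\det X|^{1/m} + (\det Z)^{1/m}|\det Y|^{1/m}.
\]
If $Y$ is invertible, then $XY^{-1}$ is positive semi-definite, and this is Minkowski's determinant inequality. If only $X$ is invertible, then $YX^{-1}$ is positive semi-definite, and the claim follows from $\det(I + ZYX^{-1}) \geq 1$. If both are singular, there is nothing to prove.
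\end{proof}

Fix a lamination as in Section \ref{sec:convexity}. For every leaf $e = (v,v')$ choose $g(e) \in Sp(2m,\mathbb R)$ with $g(e)V_+ = \xi(v)$ and $g(e)V_- = \xi(v')$. We make this choice such that $g(\gamma e) = \rho(\gamma)g(e)$ and $g(\bar e) = g(e){\bf w}$ up to sign. Put ${\bf M}(e,e') = g(e)^{-1}g(e')$. Its corner matrices ${\bf T}_s$ and its crossing matrix ${\bf C} = {\bf M}(e_0,e_0')$ have the form ${\bf u}(Z){\bf d}(A)$ with $Z$ positive definite.

We now define a point $x$ of the cone ${\cal C}$ for $n = 2$. The three Lagrangians at the vertices of a triangle are a translate of the tensor product of a positive triple of lines in $\mathbb R^2$ with $\mathbb R^m$. Hence
\[ {\bf T}_s = {\bf d}(A_s)^{-1}(\hat T_s \otimes I)\,{\bf w}^{-1}{\bf d}(A_{s-1}){\bf w}
\]
for some invertible $A_s$ and some positive triangular $2 \times 2$ matrices $\hat T_s$ satisfying \eqref{triangle}. It follows that the matrices
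\[ T_s = |{\bf T}_s| = |{\bf d}(A_s)|^{-1}\,\hat T_s\,w^{-1}|{\bf d}(A_{s-1})|\,w
\]
are positive triangular and satisfy \eqref{triangle} too. We take them as the corner matrices of $x$, and we let $E$ be the diagonal part of $|{\bf C}|$.

The diagonal blocks of block triangular matrices are multiplicative. Thus $H_{11}$ and $(H'_{11})^{-1}$ both equal $|\det \rho(\delta)|_{\xi(a)}|^{1/m} < 1$, and $x \in {\cal C}$. By Lemma \ref{lem:onto} the representation $j = \rho_x$ is Fuchsian. By construction $\ell_m(\rho(\delta)) = m\,\ell_1(j(\delta))$.

By invariance we have ${\bf C} = {\bf M}(e_0,e_p)^r\,{\bf C}\,{\bf M}(e'_{p'},e'_0)^r$ for every $r$. Lemma \ref{lem:minkowski} gives
\[ |{\bf C}| \geq N^r\,|{\bf C}|\,N'^r \geq N^rEN'^r,
\]
and in the limit $|{\bf C}| \geq C$. Let $e \prec e'$. The factorization of Lemma \ref{lem:factorization} applies to ${\bf M}(e,e')$ and to $M_x(e,e')$ with the same sequence of factors. Since $|P^T| = |P|^T$, Lemma \ref{lem:minkowski} yields
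\[ |{\bf M}(e,e')| \geq M_x(e,e').
\]

Finally, suppose that $\gamma$ is not conjugate to a power of $\delta$, and choose a leaf with $e \prec \gamma e$. The matrix $P = {\bf M}(e,\gamma e)$ is conjugate to $\pm\rho(\gamma)$, and
\[ |P^r| = |{\bf M}(e,\gamma^re)| \geq M_x(e,\gamma e)^r.
\]
The $m$-th powers of the entries of $|P^r|$ are absolute values of entries of $\Lambda^mP^r$. Taking $r$-th roots and letting $r \to \infty$, we obtain $\ell_m(\rho(\gamma)) \geq m\,\ell_1(j(\gamma))$. This proves Theorem \ref{thm:maximal}.

\end{document}
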